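\documentclass{amsart}
\usepackage{mathtools,amssymb,bm,mathrsfs}
\usepackage[centering]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{pretheorem}{Theorem}
\renewcommand{\thepretheorem}{\Alph{pretheorem}}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\house}[1]{\overline{\lvert#1\rvert}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\DC}{DC}

\begin{document}

\title{Exponentials of sparse series and the digits of $\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a theorem of Hermite--Lindemann type for sparse series in a Pisot or
Salem base. It implies that, in every such base, the first $N$ digits of $\pi$
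and of every non-zero real logarithm of an algebraic number contain at least
$c(\log N)^2$ digit changes for $N\ge N_0$, where $c>0$ and $N_0$ are effective.
It also shows, for example, that the numbers
\[
\exp\biggl(\sum_{n=1}^{\infty}2^{-\lfloor\exp(n^{2/3})\rfloor}\biggr)
\quad\text{and}\quad
\cos\biggl(\sum_{n=1}^{\infty}2^{-\lfloor\exp(n^{2/3})\rfloor}\biggr)
\]
are transcendental.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec:intro}

Let $q>1$ and $\xi$ be real numbers, and let
$\xi=\lfloor\xi\rfloor+\sum_{n\ge1}\varepsilon_nq^{-n}$, where
$(\varepsilon_n)_{n=1}^\infty$ is the greedy expansion in base $q$ of the
fractional part of $\xi$. We count the digit changes of $\xi$ by
\[
\DC_q(\xi,N)\coloneqq\#\{1\le n\le N\mid\varepsilon_n\neq\varepsilon_{n+1}\}.
\]
For an integer base $b\ge2$, almost all $\xi$ satisfy
$\DC_b(\xi,N)\sim(1-1/b)N$, and the same is expected of constants such as
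$\sqrt2$, $\pi$ and $\log2$. In 1953, Mahler~\cite{Mahler} showed that $\pi$ has
finite irrationality exponent. A long run of equal digits yields a good rational
approximation, and so his result gives
\begin{equation}\label{eq:Mahler}
\DC_b(\pi,N)\gg\log N.
\end{equation}
For algebraic irrationals, the order $\log N$ was surpassed long ago.
Bailey, Borwein, Crandall and Pomerance~\cite{BBCP} proved that a real algebraic
number of degree $d\ge2$ has $\gg N^{1/d}$ ones among its first $N$ binary
digits, and Bugeaud and Evertse~\cite{BE} proved that it has
$\gg(\log N)^{3/2}(\log\log N)^{-1/2}$ digit changes in every integer base.
For $\pi$, Rivoal~\cite{Rivoal} observed that an analogue of Ridout's theorem
would improve the logarithmic bound in base $2$. After OpenAI~\cite{OpenAI} had
shown that the irrationality exponent of $\pi$ is $2$, Yu~\cite{Yu,Yu2} obtained
such an analogue and deduced the following.

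\begin{pretheorem}[{\cite[Corollary~1.4]{Yu}}]\label{thm:Yu}
For every integer $b\ge2$, we have $\DC_b(\pi,N)/\log N\to\infty$ as
$N\to\infty$.
\end{pretheorem}

The proof of Theorem~\ref{thm:Yu} is ineffective and supplies no rate of growth.
It leaves the problem of improving \eqref{eq:Mahler} effectively, and by a power
of $\log N$ as in \cite{BE}. We solve this problem with the exponent $2$, both
for $\pi$ and for the real logarithms of all algebraic numbers. The bound comes
from a general result on sparse series, for which we use the setting of Kaneko,
Suzuki and Tachiya~\cite{KST}.

\begin{definition}
A real algebraic integer $q>1$ is a \emph{Pisot or Salem number} if all its
other conjugates over $\Q$ lie in the closed unit disc.
\end{definition}

This class contains the integers $b\ge2$. We write $\house{\alpha}$ for the
largest modulus of a conjugate of an algebraic number $\alpha$. For a sequence
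$\bm a=(a(n))_{n=1}^{\infty}$, we put
\[
\mathcal N_{\bm a}\coloneqq\{n\ge1\mid a(n)\ne0\}
\quad\text{and}\quad
\mathcal N_{\bm a}(x)\coloneqq\mathcal N_{\bm a}\cap[1,x).
\]
Our main theorem places no condition on the signs of the coefficients.

\begin{theorem}\label{thm:main}
Let $q$ be a Pisot or Salem number and $\delta$ be a non-zero complex number with
$\delta^2\in\Q$. Let $\bm a$ be a sequence of algebraic integers of $\Q(q)$ such
that
\begin{equation}\label{eq:growth}
\house{a(n)}\le\exp\biggl(\frac{Bn}{(\log 2n)^2}\biggr)\quad\text{for $n\ge1$}
\end{equation}
with a constant $B>0$, and put $\xi\coloneqq\sum_{n=1}^\infty a(n)q^{-n}$.
Suppose that $\xi\ne0$ and that $e^{\delta\xi}$ is algebraic. Then there are
effectively computable constants $c,x_0>0$, depending only on $q$, $\delta$, $B$
and $\xi$, such that
\[
\#\bigl(\mathcal N_{\bm a}\cap[x^c,x)\bigr)\ge c(\log x)^2
\quad\text{for $x\ge x_0$}.
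\]
\end{theorem}

Applying Theorem~\ref{thm:main} to the differences of consecutive digits gives
the announced improvement of Theorem~\ref{thm:Yu}.

\begin{theorem}\label{thm:digits}
Let $q$ and $\delta$ be as in Theorem~\ref{thm:main}, and let $\xi$ be a non-zero
real number such that $e^{\delta\xi}$ is algebraic. Then there are effectively
computable constants $c,N_0>0$ such that
\[
\DC_q(\xi,N)\ge c(\log N)^2\quad\text{for $N\ge N_0$}.
\]
\end{theorem}

\begin{example}
With $\delta=\sqrt{-1}$ or $\delta=1$, Theorem~\ref{thm:digits} applies to
\[
\pi,\quad \arctan\alpha\quad\text{and}\quad\log\alpha
\]
for every positive algebraic number $\alpha\ne1$. In particular, each of the
digits $0$ and $1$ occurs $\gg(\log N)^2$ times among the first $N$ binary digits
of $\pi$, and likewise of $\log2$. By the class number formula, the theorem also
applies to $L(1,\chi)$ for every primitive quadratic character $\chi$, with
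$\delta$ a square root of the corresponding discriminant.
\end{example}

Theorem~\ref{thm:digits} is still far from the expected linear growth, and we do
not obtain a positive power of $N$.

Read as a transcendence criterion, Theorem~\ref{thm:main} is an analogue of the
Hermite--Lindemann theorem in which the algebraic exponent is replaced by a
sparse series.

\begin{corollary}\label{cor:HL}
Let $q$, $\delta$ and $\bm a$ be as in the first two sentences of
Theorem~\ref{thm:main}. If $\xi=\sum_{n=1}^\infty a(n)q^{-n}$ is non-zero and
\[
\varliminf_{x\to\infty}\frac{\#\mathcal N_{\bm a}(x)}{(\log x)^2}=0,
\]
then $e^{\delta\xi}$ is transcendental. In particular, so are $e^\xi$,
$\cos\xi$ and $\sin\xi$.
\end{corollary}

\begin{example}
Corollary~\ref{cor:HL} applies to $\xi=\sum_{k\ge1}q^{-n_k}$ whenever the
positive integers $n_1<n_2<\cdots$ satisfy
$\varlimsup_{k\to\infty}k^{-1/2}\log n_k=\infty$. The choice $q=2$ and
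$n_k=\lfloor\exp(k^{2/3})\rfloor$ gives the numbers in the abstract.
\end{example}

Since \eqref{eq:growth} allows large coefficients, we can also treat products of
series. By a \emph{lacunary number in base $q$} we mean a sum
$\sum_{k\ge1}c_kq^{-n_k}$ with bounded rational integers $c_k$ and positive
integers $n_1<n_2<\cdots$ such that $\varliminf_{k\to\infty}n_{k+1}/n_k>1$.

\begin{corollary}\label{cor:lacunary}
Let $q$ and $\delta$ be as in Theorem~\ref{thm:main}, and let $\xi$ be a non-zero
element of the $\Q(q)$-algebra generated by all lacunary numbers in base $q$.
Then $e^{\delta\xi}$ is transcendental. In particular, this algebra contains
neither $\pi$ nor $\log2$.
\end{corollary}

We prove Theorem~\ref{thm:main} in Section~\ref{sec:main} by Laurent's method of
interpolation determinants~\cite{Laurent}. The matrix is a variant of the one in
\cite{OpenAI}, which consists of weighted Taylor coefficients along truncated
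logarithms, with one variable for each approximation. The idea of extracting a
large power of the base from its determinant is due to Yu~\cite[Section~3]{Yu}.
The conjugates of $q$ are handled by a norm argument as in \cite[Lemma~1]{KST}.
The interpolation theorem of \cite{OpenAI} requires approximations of widely
separated heights, and we do not use it. Its place is taken by
Lemma~\ref{lem:rank}, which admits all the partial sums of $\xi$ from two long
ranges at once. That lemma is proved by reduction modulo a prime, a device
familiar from Hurwitz's proof of the transcendence of $e$. The leading terms of
our two estimates for the determinant then cancel, and the bound $(\log x)^2$
comes from the next term. Theorem~\ref{thm:digits} is deduced in
Section~\ref{sec:digits}, and the corollaries in Section~\ref{sec:cor}.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We begin by counting lattice points in a simplex.

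\begin{lemma}\label{lem:count}
Let $c_1,\dots,c_m>0$. Put $C\coloneqq m!\,c_1\cdots c_m$ and
$\|\bm n\|\coloneqq\sum_i c_in_i$ for $\bm n\in\Z_{\ge0}^m$.
\begin{enumerate}
\item[\textup{(i)}]
As $H\to\infty$, there are $(1+o(1))H^m/C$ vectors with $\|\bm n\|<H$, and the
mean of $n_i$ over these vectors is $H/((m+1)c_i)+o(H)$.
\item[\textup{(ii)}]
If no vector occurs more than $\mu$ times in the list $\bm n_1,\dots,\bm n_D$,
then
\[
\frac1D\sum_{\nu=1}^D\|\bm n_\nu\|
\ge\frac{m}{m+1}\biggl(\frac{CD}{\mu}\biggr)^{1/m}-\sum_{i=1}^mc_i .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows by comparing sums with integrals over the simplex. For (ii),
arrange the list in increasing order of $\|\cdot\|$. The unit cubes attached to
its first $\nu$ members lie in the simplex
$\{\bm x\in\mathbb R_{\ge0}^m\mid\sum c_ix_i\le\|\bm n_\nu\|+\sum c_i\}$.
Hence $\nu\le\mu(\|\bm n_\nu\|+\sum c_i)^m/C$, and we conclude by using
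$\sum_{\nu\le D}\nu^{1/m}\ge\frac{m}{m+1}D^{1+1/m}$.
\end{proof}

For the rest of this section, we assume the hypotheses of
Theorem~\ref{thm:main}. The constants $C_1,C_2$ and those implied by $O$ and
$\ll$ are effective and depend only on $q,\delta,B,\xi$. Let $M$ be an integer
which is large in terms of these data, and put $\Lambda\coloneqq(\log M)^2$.

Choose a positive integer multiple $\gamma$ of $1/\delta$ with $\gamma^2\in\Z$.
Then $\alpha\coloneqq e^{\xi/\gamma}$ is algebraic. Let
$\alpha_1=\alpha,\alpha_2,\dots,\alpha_g$ be its conjugates, and let $b_0$ be a
positive integer such that $b_0\alpha$ and $b_0/\alpha$ are algebraic integers.
Define
\[
\mathcal T\coloneqq
\{\alpha_1^{n_1}\cdots\alpha_g^{n_g}\mid n_1,\dots,n_g\in[-M,M]\cap\Z\}
\quad\text{and}\quad T\coloneqq\#\mathcal T\le(2M+1)^g .
\]
This set is stable under conjugation and inversion. For $\eta\in\mathcal T$, the
number $b_0^{gM}\eta$ is an algebraic integer and $\house{\eta}\le e^{O(M)}$.
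We also set
\[
v\coloneqq\biggl\lceil\frac{\log M}{\log q}\biggr\rceil,\qquad
E\coloneqq M^{g+3},\qquad
w\coloneqq\frac{vE}{T}\gg M^3 .
\]

Next we choose a prime. The partial sums
$\xi_h\coloneqq\sum_{n\le h}a(n)q^{-n}$ are non-zero for $h\ge M$, since
$\xi\neq0$. With $\mathrm N$ denoting the norm from $\Q(q)$ to $\Q$, the product
\[
b_0\gamma^2\,\mathrm N(q)\prod_{M\le h\le M^2}\mathrm N(q^h\xi_h)
\prod_{\substack{\eta,\eta'\in\mathcal T\\ \eta\ne\eta'}}b_0^{gM}(\eta-\eta')
\]
is a non-zero rational integer of modulus at most $\exp(O(M^4+M^{2g+1}))$.
By Chebyshev's estimates, some prime $p\in(M^{2g+3},2M^{2g+3}]$ does not divide
it. Thus the numbers
\begin{equation}\label{eq:units}
q,\quad\gamma,\quad\xi_h\ \ (M\le h\le M^2),\quad
\eta,\quad\eta-\eta'\ \ (\eta,\eta'\in\mathcal T,\ \eta\ne\eta')
\end{equation}
are units at every prime above $p$.

Cut the two intervals $[M,M^2]$ and $[pv,pvE]$ at those interior points which
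belong to $\mathcal N_{\bm a}$ or are powers of $2$. Let $[h_i,e_i]$ for
$1\le i\le k$ be the resulting pieces in increasing order, the first $r$ of them
forming $[M,M^2]$, and put $m\coloneqq k+1$. Then $e_i=h_{i+1}$ for $i\ne r,k$,
and
\begin{equation}\label{eq:ratios}
h_i<e_i\le2h_i,\qquad\prod_{i=1}^k\frac{e_i}{h_i}=ME .
\end{equation}
As $pvE<M^{3g+7}$, we have
\begin{equation}\label{eq:m}
m\le\#\bigl(\mathcal N_{\bm a}\cap[M,M^{3g+7})\bigr)+O(\log M).
\end{equation}
Our goal is to show $m\gg\Lambda$, and so we assume from now on that
$m\le\Lambda$.

Put $\beta_i\coloneqq\xi_{h_i}$ and $A_i\coloneqq\exp(C_1h_i/\Lambda)$ with a
large constant $C_1$. Then $A_i\ge M$. Since $a(n)=0$ for $h_i<n<e_i$, the bound
\eqref{eq:growth} gives
\begin{equation}\label{eq:approx}
|\xi-\beta_i|\le\sum_{n\ge e_i}e^{Bn/\Lambda}q^{-n}\le A_iq^{-e_i}.
\end{equation}
The number $q^{h_i}\beta_i$ is an algebraic integer. If $\sigma$ is an embedding
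with $q^\sigma\ne q$, then $|q^\sigma|\le1$, and hence
\begin{equation}\label{eq:conj}
|(q^{h_i}\beta_i)^\sigma|\le\sum_{n\le h_i}\house{a(n)}\le A_i .
\end{equation}

We now define the interpolation matrix. Let
\[
\lambda_i(t)\coloneqq\gamma\sum_{1\le s<e_i/v}\frac{(-1)^{s-1}}{s}\,t^s
\quad\text{for $1\le i\le k$}.
\]
For $\eta\in\mathcal T$ and an integer $0\le j<M$, let $\Phi_{\eta,j}$ be the
substitution
\[
Y\longmapsto\eta(1+t),\qquad
X_i\longmapsto j\beta_i+\lambda_i(t)+u_i\quad(1\le i\le k),
\]
which takes polynomials in $Y,X_1,\dots,X_k$ to polynomials in
$t,u_1,\dots,u_k$. We give the monomials $Y^lX^I$ and $t^su^J$ the weighted
degree and the weighted order
\[
\deg(l,I)\coloneqq wl+\sum_{i=1}^kh_iI_i
\quad\text{and}\quad
\ord(s,J)\coloneqq vs+\sum_{i=1}^ke_iJ_i .
\]
Let $H$ be a further parameter and put $\theta\coloneqq H/(m+1)$. The symbol $o$
refers to $H\to\infty$ with $M$ fixed. We always take $H$ large in terms of $M$,
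so that a term $o(H)$ may be absorbed in $O(\theta)$. Let $\mathscr R$ be the set
of all $(\eta,j,s,J)$ with $\eta\in\mathcal T$, $0\le j<M$ and $\ord(s,J)<H$.
By Lemma~\ref{lem:count}\,(i) and \eqref{eq:ratios},
\begin{equation}\label{eq:D}
D\coloneqq\#\mathscr R
=(1+o(1))\frac{TMH^m}{m!\,v\,e_1\cdots e_k}
=(1+o(1))\frac{H^m}{m!\,w\,h_1\cdots h_k}.
\end{equation}
Put $H_0\coloneqq M^2+(p+1)vE$, and write $[t^su^J]$ for the coefficient of
$t^su^J$. By \eqref{eq:D}, the matrix in the next lemma has $(1+o(1))D$ columns.

\begin{lemma}\label{lem:rank}
The matrix with entries $[t^su^J]\,\Phi_{\eta,j}(Y^lX^I)$, whose rows are indexed
by $(\eta,j,s,J)\in\mathscr R$ and whose columns are indexed by the pairs $(l,I)$
with $\deg(l,I)<H+H_0$, has rank $D$.
\end{lemma}

\begin{proof}
We work in a number field containing $q$, $\gamma$, $\mathcal T$ and an element
$\varpi$ with $\varpi^{2p}=p$. Fix a prime $\mathfrak p$ above $p$, with residue
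field $\F$ and with valuation $\nu$ normalized by $\nu(p)=1$. Put
$\kappa_i\coloneqq\beta_i$ for $i\le r$ and
$\kappa_i\coloneqq\gamma\varpi^p/p$ for $i>r$. Substituting
$t=\varpi\tau$ and $u_i=\kappa_iU_i$ only multiplies the rows by non-zero
constants. Define
\[
P(Y)\coloneqq\prod_{\eta\in\mathcal T}(Y-\eta),\qquad
W\coloneqq P(Y)/\varpi,\qquad Z_i\coloneqq X_i/\kappa_i .
\]
We claim that the images of $Y$, $W$ and $Z_i$ under $\Phi_{\eta,j}$ are
$\mathfrak p$-integral polynomials in $\tau,U_1,\dots,U_k$ with the reductions
\begin{equation}\label{eq:reduction}
Y\mapsto\eta,\qquad W\mapsto\eta P'(\eta)\tau,\qquad
Z_i\mapsto
\begin{cases}
j+U_i&\text{for $i\le r$},\\
\tau^p+U_i&\text{for $i>r$}.
\end{cases}
\end{equation}
This is clear for $Y$ and $W$. For $i\le r$, the number $\beta_i$ is a unit by
\eqref{eq:units}, and $\lambda_i(\varpi\tau)$ reduces to zero because
$e_i/v<p$. For $i>r$, we have $\nu(\kappa_i)=-1/2$, so that $j\beta_i/\kappa_i$
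reduces to zero. In this case $e_i/v>p$, and the coefficient of $\tau^p$ in
$\lambda_i(\varpi\tau)/\kappa_i$ is $1$. Every other term $\tau^s$ has a
coefficient of valuation $s/(2p)-\nu(s)+1/2$, which is positive for $s\ne p$
since $p\ge5$. This proves \eqref{eq:reduction}.

Let $\phi_j\colon\F[\tau,Z]\to\F[\tau,U]$ be the isomorphism which fixes $\tau$
and acts on the $Z_i$ as in \eqref{eq:reduction}. We say that $G\in\F[\tau,Z]$
has \emph{order at least $y$} if, for each $0\le j<M$, all monomials
$\tau^sU^J$ of $\phi_j(G)$ satisfy $\ord(s,J)\ge y$. Lower bounds for the order
add under multiplication. Let $\mathfrak a$ be the ideal of polynomials of order
at least $H$. It is the intersection of $M$ ideals, the $j$th of which contains
a power of $Z_1-j$. These are pairwise comaximal as $M<p$. By the Chinese
remainder theorem, the coefficients $[\tau^sU^J]\phi_j(G)$ with $\ord(s,J)<H$
and $0\le j<M$ therefore form a system of coordinates on
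$\F[\tau,Z]/\mathfrak a$.

Give $\tau$ the degree $vE$ and $Z_i$ the degree $h_i$. We shall prove that
\begin{equation}\label{eq:span}
\text{$\F[\tau,Z]/\mathfrak a$ is spanned by the monomials of degree less than
$H+M^2+pvE$}.
\end{equation}
This implies the lemma. Indeed, let $\tau^lZ^I$ be one of these monomials. As
$\deg W=wT=vE$, the polynomials $Y^nW^lZ^I$ with $0\le n<T$ have degree less than
$H+H_0$. By \eqref{eq:units}, the elements of $\mathcal T$ are distinct modulo
$\mathfrak p$ and the numbers $\eta P'(\eta)$ are units. Hence, for any given
$\eta$, some linear combination of the reduced coefficient vectors of these $T$
polynomials equals the coordinate vector of $\tau^lZ^I$ in the rows belonging to
$\eta$ and vanishes in all other rows. So \eqref{eq:span} gives $D$ polynomials
of degree less than $H+H_0$ whose coefficient vectors are linearly independent
modulo $\mathfrak p$, as required.

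To prove \eqref{eq:span}, put $h_{k+1}\coloneqq e_k=pvE$ and
\[
V_1\coloneqq Z_1,\qquad V_{r+1}\coloneqq Z_{r+1},\qquad
V_{k+1}\coloneqq\tau^p-Z_k,\qquad
V_i\coloneqq Z_i-Z_{i-1}\quad\text{for all other $i\le k$}.
\]
Each $V_i$ has degree at most $h_i$. For $i\ge2$, it also has order at least
$h_i$, because
\[
\phi_j(V_{r+1})=\tau^p+U_{r+1},\qquad\phi_j(V_{k+1})=-U_k,\qquad
\phi_j(V_i)=U_i-U_{i-1}\quad\text{for the other $i\ge2$},
\]
while $h_{r+1}=pv$, and $h_i=e_{i-1}$ for the remaining $i\ge2$. The ring
$\F[\tau,Z]$ is spanned by the products $\tau^lV^I$ with $0\le l<p$ and
$I\in\Z_{\ge0}^{k+1}$. We show by induction on $I_1+\dots+I_r$ that each of them
is congruent modulo $\mathfrak a$ to a polynomial of degree less than
$H+M^2+pvE$.

There is nothing to prove unless $\sum_i h_iI_i\ge H+M^2$. In that case,
substitute $V_1=Z_r-V_2-\dots-V_r$. Since $h_i\ge h_1=M$, this writes
$\tau^lV^I$ as a linear combination of terms
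\[
\tau^lZ_r^{n}\prod_{i\ge2}V_i^{I_i'}
\quad\text{with}\quad
n+\sum_{i=2}^rI_i'=\sum_{i=1}^rI_i
\quad\text{and}\quad
Mn+\sum_{i\ge2}h_iI_i'\ge H+M^2 .
\]
The polynomial $R\coloneqq\prod_{0\le j<M}(Z_r-j)$ has order at least $e_r=M^2$.
Write $n=n'+Mn''$ with $0\le n'<M$, and replace $Z_r^n$ in the above term by
$Z_r^{n'}R^{n''}$. The result has order at least
$M^2n''+\sum_{i\ge2}h_iI_i'\ge H$, and so it lies in $\mathfrak a$. The
difference $Z_r^n-Z_r^{n'}R^{n''}$ involves only powers of
$Z_r=V_1+\dots+V_r$ with exponent less than $n$, and it is zero if $n=0$.
Hence the induction hypothesis applies to what remains, and \eqref{eq:span}
follows.
\end{proof}

Fix a set $\mathscr C$ of $D$ columns for which the corresponding determinant
$\Delta$ is non-zero. It omits only $o(D)$ of the available columns. Therefore
Lemma~\ref{lem:count}\,(i) gives, with an error $o(H)$ in each case,
\begin{equation}\label{eq:means}
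\begin{gathered}
\frac1D\sum_{\mathscr C}l\approx\frac{\theta}{w},\qquad
\frac1D\sum_{\mathscr C}I_i\approx\frac{\theta}{h_i},\qquad
\frac1D\sum_{\mathscr R}J_i\approx\frac{\theta}{e_i},\\
\frac1D\sum_{\mathscr C}\deg(l,I)\approx m\theta,\qquad
\frac1D\sum_{\mathscr R}\ord(s,J)\approx m\theta .
\end{gathered}
\end{equation}
We have $\log D!=o(DH)$. Also, since $w\gg M^3$ and $m\le\Lambda$,
\begin{equation}\label{eq:size}
e^{M^2l}\prod_{i=1}^kA_i^{I_i}\le e^{O(H/\Lambda)}\le e^{O(\theta)}
\quad\text{whenever $\deg(l,I)<H+H_0$}.
\end{equation}
Let $K\subset\mathbb C$ be a finite Galois extension of $\Q$ containing $q$,
$\gamma$ and $\alpha$, so that $\Delta\in K$. Below, $\sigma$ runs through its
Galois group.

\begin{lemma}\label{lem:arith}
There are rational integers $Q\ge1$ and $n^*$ with
\[
\log Q=O(D\theta)\quad\text{and}\quad
n^*\le Dm\theta\bigl(1-M^{-1/m}\bigr)+O(D\theta)
\]
such that $\Omega\coloneqq Qq^{n^*}\Delta$ is an algebraic integer and
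$|\Omega^\sigma|\le e^{O(D\theta)}$ whenever $q^\sigma\ne q$.
\end{lemma}

\begin{proof}
By the binomial theorem,
\[
\Phi_{\eta,j}(Y^lX^I)
=\sum_{I'\le I}\Phi_{\eta,0}(Y^lX^{I'})
\prod_{i=1}^k\binom{I_i}{I_i'}(j\beta_i)^{I_i-I_i'} .
\]
Thus the matrix of $\Delta$ is a product $\mathsf A\mathsf B$, where the inner
index runs over the triples $(j',l',I')$ with $0\le j'<M$ and
$\deg(l',I')<H+H_0$. The entry of $\mathsf A$ in row $(\eta,j,s,J)$ is
$[t^su^J]\Phi_{\eta,0}(Y^{l'}X^{I'})$ if $j'=j$, and is zero otherwise. The entry
of $\mathsf B$ in column $(l,I)$ is
$\prod_i\binom{I_i}{I_i'}(j'\beta_i)^{I_i-I_i'}$ if $l'=l$ and $I'\le I$, and is
zero otherwise. Let $\mathsf B'$ be obtained from $\mathsf B$ on replacing each
$\beta_i$ by the algebraic integer $q^{h_i}\beta_i$. The Cauchy--Binet formula
gives
\begin{equation}\label{eq:CB}
\Delta=\sum_Sq^{-n_S}\det\mathsf A_S\det\mathsf B_S',\qquad
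n_S\coloneqq\sum_{\mathscr C}\sum_{i}h_iI_i-\sum_S\sum_{i}h_iI_i',
\end{equation}
where $S$ runs over the sets of $D$ inner indices. There are at most
$2^{2MD}=e^{o(DH)}$ such sets. We keep only those which give a non-zero term,
and let $n^*$ be the largest of their $n_S$.

For such a set $S$, we have $\det\mathsf B_S'\ne0$. So there is a bijection from
$S$ to $\mathscr C$ under which $l'=l$ and $I'\le I$. In particular,
$n_S=\sum_{\mathscr C}\deg(l,I)-\sum_S\deg(l',I')$. Each pair $(l',I')$ occurs at
most $M$ times in $S$. By Lemma~\ref{lem:count}\,(ii) and \eqref{eq:D},
\[
\sum_S\deg(l',I')\ge Dm\theta M^{-1/m}+o(DH).
\]
Together with \eqref{eq:means}, this gives the bound for $n^*$.

Let $L_i$ be the least common multiple of the positive integers less than
$e_i/v$. Then $\log L_i\ll e_i/v$, and the coefficients of $L_i\lambda_i(t)$ are
algebraic integers. A non-zero entry of $\mathsf A$ has $J\le I'$ and equals
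\[
\eta^{l'}\,[t^s]\,(1+t)^{l'}\prod_{i=1}^k\binom{I_i'}{J_i}\lambda_i(t)^{I_i'-J_i}.
\]
It becomes an algebraic integer on multiplication by
$b_0^{gMl'}\prod_iL_i^{I_i'-J_i}$. In view of the above bijection,
$Q\det\mathsf A_S$ is an algebraic integer for
\[
Q\coloneqq b_0^{\,gM\sum_{\mathscr C}l}
\prod_{i=1}^kL_i^{\,\sum_{\mathscr C}I_i-\sum_{\mathscr R}J_i}.
\]
Hence $\Omega$ is an algebraic integer by \eqref{eq:CB}. The exponents in $Q$ are
positive by \eqref{eq:means}. Using \eqref{eq:ratios} and the inequality
$y-1\le2\log y$ for $1\le y\le2$, we obtain
\[
\log Q\ll D\theta\biggl(\frac Mw+\frac1v\sum_{i=1}^k\Bigl(\frac{e_i}{h_i}-1\Bigr)\biggr)
\ll D\theta\biggl(1+\frac{\log(ME)}{v}\biggr)\ll D\theta .
\]

Finally, let $q^\sigma\ne q$. The moduli of the coefficients of
$\lambda_i^\sigma(t)+u_i$ have sum $O(\log M)$, which is at most $A_i$. So the
entries of $\mathsf A^\sigma$ are bounded by
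$e^{O(Ml')}\prod_iA_i^{I_i'}$. By \eqref{eq:conj}, those of
$(\mathsf B')^\sigma$ are bounded by $\prod_i(2MA_i)^{I_i}$. Both bounds are
$e^{O(\theta)}$ by \eqref{eq:size}. Since $|q^\sigma|^{n^*-n_S}\le1$, the
expansion \eqref{eq:CB} yields
$|\Omega^\sigma|\le2^{2MD}Q(D!)^2e^{O(D\theta)}\le e^{O(D\theta)}$.
\end{proof}

\begin{lemma}\label{lem:analytic}
If $q^\sigma=q$, then
\[
\log|\Delta^\sigma|\le-Dm\theta\bigl((M/2)^{1/m}-1\bigr)\log q+O(D\theta).
\]
\end{lemma}

\begin{proof}
The automorphism $\sigma$ fixes every $\beta_i$, permutes $\mathcal T$ and sends
$\gamma$ to $\pm\gamma$. Hence $\pm\Delta^\sigma$ is the determinant formed with
the same columns and with $\gamma^\sigma$ in place of $\gamma$. Changing the sign
of $\gamma$ replaces $\alpha$ by $1/\alpha$ and preserves $\mathcal T$. The
argument is therefore the same for both signs, and we give it for $\Delta$.

All the numbers $\eta\alpha^{-j}$ with $\eta\in\mathcal T$ and $0\le j<M$ belong
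to the set $\mathcal T'\coloneqq\mathcal T\cup\alpha^{-M}\mathcal T$, which has
at most $2T$ elements. Put $\rho\coloneqq C_2Mq^v\ll M^2$ with a large constant
$C_2$, and define
\[
z_{j,0}\coloneqq\frac{j\xi+\gamma\log(1+t)}{\rho},\qquad
z_{j,i}\coloneqq
\frac{j(\beta_i-\xi)+\lambda_i(t)-\gamma\log(1+t)+u_i}{A_i^3}\quad(1\le i\le k).
\]
Consider the polydisc $|t|\le q^{-v}$, $|u_i|\le q^{-e_i}$, and note that
$q^{-v}\le1/2$. On this polydisc we have
$|\lambda_i(t)-\gamma\log(1+t)|\le2|\gamma|q^{-e_i}$, and so, by
\eqref{eq:approx},
\begin{equation}\label{eq:z}
|z_{j,0}|\le q^{-v}\quad\text{and}\quad|z_{j,i}|\le q^{-e_i}.
\end{equation}
For $\zeta\in\mathcal T'$ and $(l,I)\in\mathscr C$, we introduce the entire
function
\[
F_{\zeta,l,I}(z_0,\dots,z_k)\coloneqq
\bigl(\zeta e^{\rho z_0/\gamma}\bigr)^l\prod_{i=1}^k(\rho z_0+A_i^3z_i)^{I_i}.
\]
By \eqref{eq:size}, it is bounded by $e^{O(\theta)}$ on the unit polydisc, and
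hence so are its Taylor coefficients. The relation $e^{\xi/\gamma}=\alpha$ gives
\[
\Phi_{\eta,j}(Y^lX^I)=F_{\eta\alpha^{-j},\,l,I}(z_{j,0},\dots,z_{j,k}).
\]

Expanding the right-hand side, we write the matrix of $\Delta$ as a product
$\mathsf G\mathsf F$ with inner index
$(\zeta,\bm n)\in\mathcal T'\times\Z_{\ge0}^{m}$, where
$\bm n=(n_0,\dots,n_k)$. The entry of $\mathsf F$ in column $(l,I)$ is the
coefficient of $z^{\bm n}$ in $F_{\zeta,l,I}$. The entry of $\mathsf G$ in row
$(\eta,j,s,J)$ is $[t^su^J]\prod_{i=0}^kz_{j,i}^{n_i}$ if
$\zeta=\eta\alpha^{-j}$, and is zero otherwise. By \eqref{eq:z} and Cauchy's
inequality, its modulus is at most $q^{\ord(s,J)-\ord(\bm n)}$. All the series
involved converge absolutely, so the Cauchy--Binet formula applies. With
\eqref{eq:means}, it gives
\begin{equation}\label{eq:CB2}
|\Delta|\le e^{O(D\theta)}q^{Dm\theta}\sum_Sq^{-\ord(S)},\qquad
\ord(S)\coloneqq\sum_{(\zeta,\bm n)\in S}\ord(\bm n),
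\end{equation}
where $S$ runs over the sets of $D$ inner indices.

Each vector $\bm n$ occurs at most $2T$ times in $S$. By
Lemma~\ref{lem:count}\,(ii) and \eqref{eq:D}, we have $\ord(S)\ge y$ for all
$S$, with a number
\[
y=Dm\theta(M/2)^{1/m}+o(DH).
\]
Therefore
\[
\sum_Sq^{-\ord(S)}
\le q^{-(1-1/H)y}\biggl(2T\sum_{\bm n}q^{-\ord(\bm n)/H}\biggr)^{D}
\le q^{-y}e^{o(DH)},
\]
since the sum over $\bm n$ grows polynomially in $H$. Inserting this in
\eqref{eq:CB2} proves the lemma.
\end{proof}

It remains to compare the two estimates.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $d$ be the degree of $q$. The automorphisms which fix $q$ make up a
proportion $1/d$ of the Galois group of $K$. The algebraic integer $\Omega$ is
non-zero by the choice of $\mathscr C$, and so its norm has modulus at least $1$.
By Lemmas~\ref{lem:arith} and~\ref{lem:analytic},
\[
0\le\frac1{[K:\Q]}\sum_\sigma\log|\Omega^\sigma|
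\le-\frac{\log q}{d}\,Dm\theta\bigl((M/2)^{1/m}+M^{-1/m}-2\bigr)+O(D\theta).
\]
For $y\ge0$, we have $e^y\ge1+y+y^2/2$ and $e^{-y}\ge1-y$. Hence
\[
\frac{(\log(M/2))^2}{2m}-\log2
\le m\bigl((M/2)^{1/m}+M^{-1/m}-2\bigr)\le O(1),
\]
that is, $m\gg(\log M)^2$. This was derived under the assumption
$m\le\Lambda$, and it is trivial otherwise. By \eqref{eq:m}, we conclude that
\[
\#\bigl(\mathcal N_{\bm a}\cap[M,M^{3g+7})\bigr)\gg(\log M)^2
\]
for all $M$ beyond an effective bound. The theorem follows on taking
$M=\lfloor x^{1/(3g+7)}\rfloor$.
\end{proof}

\section{Proof of Theorem~\ref{thm:digits}}\label{sec:digits}

\begin{proof}[Proof of Theorem~\ref{thm:digits}]
With the digits $\varepsilon_n$ of Section~\ref{sec:intro}, we have
\[
(q-1)\xi=(q-1)\lfloor\xi\rfloor+\varepsilon_1
+\sum_{n=1}^\infty\frac{\varepsilon_{n+1}-\varepsilon_n}{q^n}.
\]
Choose a positive integer $u$ such that $\mu\coloneqq u/(q-1)$ is an algebraic
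integer. Multiply the identity by $\mu$ and absorb the constant term in the term
with $n=1$. This gives $u\xi=\sum_{n\ge1}a(n)q^{-n}$, where the $a(n)$ are
algebraic integers of $\Q(q)$ and $a(n)=\mu(\varepsilon_{n+1}-\varepsilon_n)$
for $n\ge2$. Since $0\le\varepsilon_n<q$, the numbers $\house{a(n)}$ are bounded,
and \eqref{eq:growth} holds. Moreover,
$\#\mathcal N_{\bm a}(N)\le\DC_q(\xi,N)+1$. We now apply
Theorem~\ref{thm:main} with $u\xi$ and $\delta/u$ in place of $\xi$ and $\delta$.
\end{proof}

\section{Proofs of Corollaries~\ref{cor:HL} and~\ref{cor:lacunary}}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:HL}]
If $e^{\delta\xi}$ were algebraic, Theorem~\ref{thm:main} would give
$\#\mathcal N_{\bm a}(x)\gg(\log x)^2$ for all large $x$, contrary to the
hypothesis. For the last assertion, note that $e^{\sqrt{-1}\,\xi}$ is algebraic
as soon as $\cos\xi$ or $\sin\xi$ is.
\end{proof}

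\begin{proof}[Proof of Corollary~\ref{cor:lacunary}]
We claim that a product of $\ell\ge1$ lacunary numbers in base $q$ can be written
as $\sum_{n\ge1}a(n)q^{-n}$, where the $a(n)\in\Z[q]$ satisfy \eqref{eq:growth}
for some $B$ and
\begin{equation}\label{eq:clusters}
\#\mathcal N_{\bm a}(x)\ll(\log x)(\log\log x)^{\ell}\quad\text{as $x\to\infty$}.
\end{equation}
In this proof, the implied constants may depend on the factors. Granting the
claim, some positive integer multiple $u\xi$ is a linear combination of $1$ and
such products with algebraic integer coefficients from $\Q(q)$.
Corollary~\ref{cor:HL} then applies to $u\xi$ and $\delta/u$.

Let $\mathcal E$ be the union of the sets of exponents of the $\ell$ factors. By
lacunarity,
\begin{equation}\label{eq:lacunary}
\#(\mathcal E\cap[y,y'])\ll1+\log(y'/y)\quad\text{for $1\le y\le y'$}.
\end{equation}
Each term of the expanded product is a bounded integer times
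$q^{-(n_1+\dots+n_\ell)}$, with $n_1,\dots,n_\ell\in\mathcal E$. For such a term,
put
\[
N\coloneqq\max_in_i,\qquad
y\coloneqq\biggl\lceil\frac{N}{(\log3N)^2}\biggr\rceil,\qquad
n\coloneqq\sum_{i=1}^{\ell}\max(n_i,y).
\]
Then $N\le n\le\ell N$ and $q^{-(n_1+\dots+n_\ell)}=q^{s}q^{-n}$, where
$0\le s\le\ell y\ll n/(\log2n)^2$. We let this term contribute to $a(n)$. By
\eqref{eq:lacunary}, each $a(n)$ receives $O((\log2n)^\ell)$ contributions. Since
$\house{q^s}=q^s$, this proves \eqref{eq:growth}. If $n<x$, there are
$O(\log x)$ choices for $N$. Once $N$ is fixed, each $\max(n_i,y)$ is either $y$
or an element of $\mathcal E\cap[y,N]$, which leaves $O(\log\log x)$ choices by
\eqref{eq:lacunary}. This proves \eqref{eq:clusters}, and hence the corollary.
\end{proof}

\end{document}
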